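\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\def\R{\mathbb R}\def\E{\mathbb E}\def\P{\mathbb P}
\def\GG{\Gamma}\def\dd{\delta}\def\kk{\kappa}\def\pp{\partial}
\def\ad{\operatorname{ad}}\def\Ad{\operatorname{Ad}}
\def\fG{\mathfrak G}\def\fe{\mathfrak e}\def\fh{\mathfrak h}\def\fk{\mathfrak k}
\def\fs{\mathfrak s}\def\fa{\mathfrak a}\def\fl{\mathfrak l}
\def\B{\mathcal B}\def\K{\mathcal K}\def\M{\mathcal M}\def\EE{\mathscr E}

\title{\bf Uniform Heat Kernel and Derivative Estimates for Hypoelliptic Diffusions with Drift on Lie Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
For left-invariant hypoelliptic operators $\sum X_i^2+X_0$ on Lie groups of polynomial growth, we prove a doubling property of the heat kernel and a reverse Poincar\'e inequality with constants depending only on the dimension. The drift is arbitrary. As an application, on a compact group the spectral gap of such a non-reversible diffusion determines its uniform mixing time up to a dimensional factor. The proof uses a hierarchy of square fields with time-dependent weights, which is restarted a bounded number of times.
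\end{abstract}

\section{Introduction}

Estimates that hold uniformly over a family of diffusion operators are usually derived from a lower curvature bound. Degenerate operators have no such bound, and Baudoin and Garofalo \cite{BG} made up for this by adding a vertical square field. Wang \cite{W} replaced that single field by a finite hierarchy, which also covers some operators that are hypoelliptic only because of their drift. We use his idea to obtain estimates that are uniform over all left-invariant diffusions on a Lie group.

Let $G$ be a connected Lie group with Lie algebra $\mathfrak g$. For left-invariant vector fields $X_0,\dots,X_m$, put
$$L=\sum_{i=1}^mX_i^2+X_0,\qquad \GG(f)=\sum_{i=1}^m(X_if)^2 .$$
Let $g_t$ be the $L$-diffusion started at the identity $e$, let $\mu_t$ be its law, and let $P_tf(x)=\int f(xg)\,\mu_t(dg)$. The method of \cite{W} replaces $\GG$ by $\sum_ib_i(t)\GG^{(i)}$, where the weights depend on time and there are enough auxiliary square fields $\GG^{(i)}$ to control their own commutators. A typical outcome is
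\begin{equation}\label{RP}
\GG(P_tf)\le \frac Ct\big\{P_tf^2-(P_tf)^2\big\},
\end{equation}
where $C$ has to be computed for each operator.

Eldredge, Gordina and Saloff-Coste \cite{EGS1} asked whether heat kernel and spectral estimates on a compact Lie group can be made independent of the left-invariant metric. They treated $SU(2)$, its abelian products \cite{EGS2} and nilpotent groups \cite{EGS3}; see also \cite{BZ,La,So}. All these works concern $X_0=0$, as do the reverse Poincar\'e inequality on Carnot groups in \cite{BB} and the recent gradient bounds in \cite{LY}.

We settle the non-reversible form of this problem, in which the estimates must also be independent of the drift. It is posed in \cite{EGS1} without drift only, and we know of no earlier uniform result with a drift, even on $SU(2)$. The reversible methods do not apply, for three reasons.
\begin{enumerate}
\item[(a)] They rest on the volume of metric balls. With a drift, the distance defined by $X_1,\dots,X_m$ may be infinite, and it ignores the dispersion that the drift creates.
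\item[(b)] A single hierarchy with weights polynomial in $t$ is accurate only until the process begins to rotate around a compact subgroup. After that time it can be wrong by an arbitrarily large factor (Subsection 4.1).
\item[(c)] The known large-time results with drift concern one fixed operator or walk. Alexopoulos \cite{Al} assumes that $X_1,\dots,X_m$ generate $\mathfrak g$, and B\'enard and Breuillard \cite{BeBr} treat random walks on nilpotent groups. Hypocoercivity \cite{Vi} gives rates and prefactors that depend on the coefficients.
\end{enumerate}

We work under the following assumption.

\paragraph{(A)} \emph{$G$ has dimension $n$ and polynomial volume growth, and the vector fields $X_1,\dots,X_m,X_0+\pp_s$ generate the Lie algebra of $G\times\R$.}

\medskip
The second part is H\"ormander's parabolic condition. It gives a smooth density $p_t$ of $\mu_t$ with respect to Haar measure, and it makes $P_tf$ smooth for bounded $f$. Let $H(t)=-\int p_t\log p_t$.

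\begin{thm}\label{T1}
Assume {\bf (A)}. There is a constant $C$, depending only on $n$, such that for all $t>0$:
\begin{enumerate}
\item[$(1)$] $\|p_t\|_\infty\le C\|p_{2t}\|_\infty<\infty$ and $0\le H(t)+\log\|p_t\|_\infty\le C$.
\item[$(2)$] The inequality $(\ref{RP})$ holds for every bounded measurable $f$.
\end{enumerate}
\end{thm}

\begin{cor}\label{C1}
Assume {\bf (A)}, let $G$ be compact with Haar measure of mass one, and let $\lambda$ be the infimum of $-\operatorname{Re}z$ over the eigenvalues $z$ of $L$ on functions of mean zero. Then $\lambda>0$, and for a constant $C$ depending only on $n$,
$$e^{-\lambda t}\le\|p_t-1\|_1\le\|p_t-1\|_\infty\le Ce^{-\lambda t/C},\qquad t\ge1/\lambda .$$
\end{cor}

For $X_0=0$, assertion (1) is the heat kernel form of the uniform doubling property of \cite{EGS1}. Our subject is the drift, and the proof does not assume the reversible case. The constant comes from a compactness argument and is not explicit.

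We do not verify a pointwise curvature inequality. We keep the weighted hierarchy of \cite{W}, close it by the Cayley--Hamilton theorem, and compare it with $L$ through an energy in which the drift is measured in a negative norm, as in \cite{Ho,AAMN}. The weighted brackets are those of \cite{NSW}. When the hierarchy ceases to be accurate, a new compact symmetry appears. We average the drift over it, remove it by a twist resembling the nilshadow construction used in \cite{Al}, and start a new hierarchy. This can happen only boundedly often. The last steps use Nash's iteration \cite{Na} and the entropy argument of \cite{KV}.

Section 2 contains the proof of Theorem \ref{T1}. Section 3 derives Corollary \ref{C1} and estimates on homogeneous spaces, Section 4 gives examples, and Section 5 removes H\"ormander's condition from (2).

\section{Proof of Theorem \ref{T1}}

The letters $C,c$ denote positive constants depending only on $n$. Polynomial growth means that $\mathfrak g$ is of \emph{type R}: every $\ad Z$ has purely imaginary spectrum \cite{Gu,Je}. Type R groups are unimodular, and their Levi factors are compact. We write $\kk$ for Killing forms, and use \cite{Ja} for standard facts on Lie algebras.

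A left-invariant square field $\sum(Z_if)^2$ is identified with the tensor $\GG=\sum Z_i\otimes Z_i$. In particular we may assume $m\le n$. Let $|\cdot|_\GG$ be the norm with unit ball $\{\sum a_iZ_i:\sum a_i^2\le1\}$; it is infinite off the span of the $Z_i$. If $\kk$ is negative definite on a subalgebra $\fk$, then $\GG^{\fk}$ denotes the square field of a basis of $\fk$ that is orthonormal for $-\kk$.

\subsection{An energy functional}

Let $\mathbf G$ be the universal cover of $G\times\R$ and $\fG$ its Lie algebra. Let $\tau:\mathbf G\to\R$ be a homomorphism, which will be a multiple of the time coordinate. Its differential is also denoted by $\tau$.

A \emph{module} is a Fr\'echet space $\EE$ with a smooth linear action of $\mathbf G$ and continuous seminorms $\|\cdot\|_R$, increasing in $R\ge1$, such that
$$\|gu\|_R\le\|u\|_{R+|\tau(g)|}.$$
For quantities indexed by $R$, we write $\alpha\preceq\beta$ if $\alpha_R\le C\beta_{R+C}$ for all $R$, and $\alpha\asymp\beta$ if also $\beta\preceq\alpha$. The index is usually omitted.

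For a \emph{pair} $(\GG,Y)$, consisting of a square field and a vector, define
$$\|\nabla_\GG u\|=\sup_{|Z|_\GG\le1}\|Zu\|,$$
$$\|z\|^*_\GG=\inf\Big\{\sum_{j\ge0}\|w_j\|:\ z=w_0+\sum_{j\ge1}Z_jw_j,\ |Z_j|_\GG\le1\Big\},$$
where the sums are finite, and
$$\dd(v;\GG,Y)=\inf_{u\in\EE}\big\{\|u-v\|+\|\nabla_\GG u\|+\|Yu\|_\GG^*\big\}.$$
The main step is to show that $\dd$ measures invariance under an approximate subgroup.

\begin{thm}\label{T2}
Let $\GG=\sum Z_i\otimes Z_i$ and $Y$ be such that the $Z_i$ and $Y$ generate $\fG$, $\tau(Z_i)=0$ and $\tau(Y)=1$. There is a symmetric, open, relatively compact neighbourhood $\B$ of $e$ in $\mathbf G$ such that:
\begin{enumerate}
\item[$(i)$] $\B^2$ is covered by $C$ left translates of $\B$;
\item[$(ii)$] $|\tau|\le C$ on $\B$, and $\tau(\B^C)\supset[-1,1]$;
\item[$(iii)$] in every module, $\dd(v;\GG,Y)\asymp\omega(v):=\sup_{g\in\B}\|gv-v\|$.
\end{enumerate}
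\end{thm}

We first list changes of the pair that preserve $\dd$. Since $[Z,W]u=Z(Wu)-W(Zu)$, we have $\dd(\cdot;\GG,Y)\asymp\dd(\cdot;\GG',Y')$ whenever $c\GG\le\GG'\le C\GG$ and
\begin{equation}\label{harm}
Y'-Y=Z+\sum_j[Z_j,W_j],\qquad |Z|_\GG+\sum_j|Z_j|_\GG|W_j|_\GG\le C .
\end{equation}

Next, let $\fa$ be an abelian algebra of derivations of $\fG$ with $\tau\circ D=0$ for $D\in\fa$. Suppose that the closure $T$ of $\exp\fa$ is compact. Put $\fe=\fG\rtimes\fa$, and extend $\tau$ by zero on $\fa$. The space $\hat\EE=C^\infty(T;\EE)$, with seminorms $\sup_\theta\|F(\theta)\|_R$, is a module for $\mathbf G\rtimes T$, and hence for $\mathbf G\rtimes\fa$, under
$$(gF)(\theta)=\theta^{-1}(g)F(\theta),\qquad(\theta_0F)(\theta)=F(\theta_0^{-1}\theta).$$
For $v\in\EE$, let $\hat v$ be the constant function with value $v$.

Let $\fs\subset\fG$ be a compact semisimple subalgebra, with compact group $S\subset\mathbf G$. Call $S$ \emph{short} for $\GG$ if any two of its points are joined in $S$ by a path of $\GG$-length at most $C$. In bounded dimension there are finitely many compact semisimple algebras, each with finitely many representations. Hence $S$ is short for $\GG^{\fs}$.

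\begin{lem}\label{L1}
\begin{enumerate}
\item[$(1)$] The algebra $\fe$ is of type R.
\item[$(2)$] For an $\fa$-invariant pair on $\fG$, $\dd(\hat v;\GG,Y)\asymp\dd(v;\GG,Y)$.
\item[$(3)$] Suppose $\fa\fs\subset\fs$, and put $\fk=\fs+\fa$. Let $(\GG_1,Y_1)$ and $(\GG_2,Y_2)$ be $\fk$-invariant pairs on $\fe$ with the same image in $\fe/\fk$, and let $S$ be short for both. Then $\dd(\hat v;\GG_1,Y_1)\asymp\dd(\hat v;\GG_2,Y_2)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Take an irreducible subquotient of the complexified adjoint module. The radical acts on it by scalars, and a Levi factor lies in $\fG$ and is compact. So all eigenvalues of $Z\in\fe$ on it have the same real part, which is linear in $Z$. This real part vanishes on $\fG$ and on $\fa$.

(2) Evaluation at $\theta=e$ gives $\succeq$. For $\preceq$, use constant competitors $\hat u$. Let $(Z_k)$ be a $\GG$-orthonormal basis, let $|Z|_\GG\le1$, and write $\theta Z=\sum c_k(\theta)Z_k$. Then $|c_k|\le1$ and $\widehat{Zw}=\sum Z_k(c_k\hat w)$, which bounds the negative norm.

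(3) Let $\Pi$ be the average over $S\rtimes T$. This group preserves every seminorm, and $Z\Pi=\Pi Z=0$ for $Z\in\fk$. Since $\hat v$ is fixed by $T$, the vector $\Pi\hat v$ is its $S$-average. Shortness therefore gives $\|\hat v-\Pi\hat v\|\le C\dd(\hat v;\GG_j,Y_j)$ for $j=1,2$. As $\dd$ is $1$-Lipschitz, we may replace $\hat v$ by $\Pi\hat v$.

Given a competitor $u$ for the first pair, use $\Pi u$ for the second. The two unit balls are invariant and agree modulo $\fk$, so $\|\nabla_{\GG_2}\Pi u\|\le\|\nabla_{\GG_1}u\|$. If $Y_1u=w_0+\sum Z_jw_j$, choose $Z_j'\in Z_j+\fk$ with $|Z_j'|_{\GG_2}\le1$. Then
$$Y_2\Pi u=\Pi Y_1u=\Pi w_0+\sum_j\int(\Ad_hZ_j')\,hw_j\,dh .$$
Expanding $\Ad_hZ_j'$ in a $\GG_2$-orthonormal basis gives $\|Y_2\Pi u\|^*_{\GG_2}\le C\sum\|w_j\|$. The two pairs play symmetric roles.
\end{proof}

\subsection{The hierarchy of square fields}

In this subsection $\fe$ is as above, and $\fk\subset\ker\tau$ is a subalgebra on which $\kk$ is negative definite. We are given a $\fk$-invariant pair $(\GG^\perp,Y)$, where $\GG^\perp=\sum U_i\otimes U_i$ has at most $\dim\fe$ terms. We assume that $|\tau(U_i)|\le C$, that $\tau(Y)=1$, and that the $U_i$, $Y$ and $\fk$ generate $\fe$.

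On the space $S^2\fe$ of symmetric tensors, of dimension $l$, consider
$$\Phi_s=s\sum_i\ad U_i\otimes\ad U_i+s^2\ad Y\otimes\ad Y .$$
This map preserves non-negative tensors, so its spectral radius $\rho(s)$ is non-decreasing in $s$. It is also continuous, with $\rho(0)=0$. Put $t=1$ if $\rho(1)\le1$. Otherwise choose $t<1$ with $\rho(t)=1$. Define
\begin{equation}\label{hier}
\GG^\sharp=\GG^\perp+t^{-1}\GG^{\fk},\qquad
\GG_s=\sum_{k<l}\Phi_s^k\big(\GG^\sharp+sY\otimes Y\big),\quad 0<s\le t .
\end{equation}
Thus $\GG_s$ is a sum of square fields of iterated brackets, weighted by powers of $s$, and it is $\fk$-invariant.

Let $|\cdot|_s$ be the norm of $s\GG_s$. The \emph{generators at scale $s$} are $\xi_0=sY$, the vectors $\sqrt s\,U_i$, and the vectors $\sqrt{s/t}\,\eta_a$, where $\GG^{\fk}=\sum\eta_a\otimes\eta_a$. Then $s\GG_s=\sum\xi_I\otimes\xi_I$, where $\xi_I$ runs over at most $C$ iterated brackets of generators, each of length at most $l$.

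\begin{lem}\label{L2}
For $s\le t$, the form $\GG_s$ is positive definite, $|[Z,W]|_s\le C|Z|_s|W|_s$, and $|\tau(Z)|\le C|Z|_{\GG_s}$.
\end{lem}

\begin{proof}
Since $\rho(s)\le1$, the coefficients of the characteristic polynomial of $\Phi_s$ are at most $2^l$ in absolute value. All terms in (\ref{hier}) are non-negative, so the Cayley--Hamilton theorem gives
$$\Phi_s\GG_s\le(1+2^l)\GG_s .$$
Hence $\ad(sY)$ and $\ad(\sqrt s\,U_i)$ preserve the range of $\GG_s$, and have norm at most $C$ on it. Each $\ad\eta_a$ preserves the range as well. It is skew-symmetric there, so its norm is at most $(-\kk(\eta_a,\eta_a))^{1/2}=1$.

The range contains the generators and is stable under them, so it equals $\fe$. It follows that $\|\ad\xi_I\|\le C$, and every unit vector is a bounded combination of the $\xi_I$. The last assertion holds because $\tau$ vanishes on brackets and on $\fk$.
\end{proof}

\begin{lem}\label{L3}
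In every module, $\dd(\cdot;\GG^\sharp,Y)\asymp\dd(\cdot;\GG_t,Y)$.
\end{lem}

\begin{proof}
(i) \emph{A calculus of kernels.} Fix a small $r=r(n)$. By Lemma \ref{L2}, the Haar density and the invariant vector fields are uniformly smooth in exponential coordinates on $\{|Z|_s<10r\}$. We normalize Haar measure to have Euclidean density one at the origin.

Let $\K$ denote any operator $\int\psi(Z)\exp(Z)\,dZ$, taken with respect to Haar measure, where $\psi$ is supported in $\{|Z|_s<r\}$ and its derivatives of each order are bounded in terms of $n$ and the order. Write $\K_0$ if in addition $\int\psi=0$. Below, $\sum$ without an index is a sum of at most $C$ terms of the indicated form, $\xi$ is a generator, and $|Z|_s\le1$. We claim:
\begin{enumerate}
\item[(K1)] $\|\K u\|\preceq\|u\|$, and $Z\K$ and $\K Z$ are of type $\K_0$;
\item[(K2)] every $\K_0$ can be written as $\sum\xi\K$, and also as $\sum\K\xi$;
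\item[(K3)] $[\xi_0,\K]$ can be written as $\sum Z\K_0$, and also as $\sum\K_0Z$.
\end{enumerate}
Property (K1) follows by integration by parts.

For (K2), write $\psi$ as the divergence of a vector field supported in the same ball, with bounded derivatives. Expand this field in a right-invariant or a left-invariant orthonormal frame. These frames are divergence free, so $\K_0=\sum Z\K$, respectively $\K_0=\sum\K Z$. Each $Z$ is a bounded combination of the $\xi_I$, and each $\xi_I$ is a polynomial in the generators without constant term. Now apply (K1).

For (K3), let $g=\exp W$ and let $(Z_a)$ be an orthonormal basis. Then
$$\xi_0g-g\xi_0=(\xi_0-\Ad_g\xi_0)g=g(\Ad_{g^{-1}}\xi_0-\xi_0).$$
Both vectors in parentheses have the form $\sum c_{ab}(W)[Z_a,Z_b]$ with uniformly smooth coefficients. So $[\xi_0,\K]$ equals $\sum[Z_a,Z_b]\K$ and also $\sum\K[Z_a,Z_b]$. Apply (K1) again.

(ii) \emph{Passing from $\GG^\sharp$ to $\GG_t$.} Let $Yu=w_0+\sum_jZ_jw_j$ with $|Z_j|_{\GG^\sharp}\le1$, and put $\varepsilon=\|\nabla_{\GG^\sharp}u\|+\sum_{j\ge0}\|w_j\|$. At scale $s$ we have
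$$\K\xi_0u=s\K w_0+\sqrt s\sum_j\K(\sqrt sZ_j)w_j .$$
Together with (K1) and (K2), this gives
\begin{equation}\label{poi}
\|\K_0u\|\preceq\sqrt s\,\varepsilon .
\end{equation}
Let $\M_s$ be the operator $\K$ given by a fixed radial bump function of mass one. The norms $|\cdot|_s$ and $|\cdot|_{s/2}$ are comparable, so $\M_s-\M_{s/2}$ is of type $\K_0$ at scale $s$. Also $\M_su\to u$ as $s\to0$. Summing (\ref{poi}) over $s=2^{-k}t$ gives $\|\M_tu-u\|\preceq\varepsilon$.

From now on $s=t$. By (K1) and (\ref{poi}), $\|\nabla_{\GG_t}\M_tu\|\preceq\varepsilon$. Moreover
\begin{equation}\label{YM}
Y\M_tu=\M_tw_0+\sum_j\M_tZ_jw_j+t^{-1}[\xi_0,\M_t]u .
\end{equation}
By (K1) and (K2), $\M_tZ_j=\sum(t^{-1/2}\xi)\K$. By (K3), the last term is $\sum(t^{-1/2}Z)(t^{-1/2}\K_0u)$. The vectors $t^{-1/2}\xi$ and $t^{-1/2}Z$ have $\GG_t$-norm at most one, so (\ref{poi}) gives $\|Y\M_tu\|^*_{\GG_t}\preceq\varepsilon$.

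(iii) \emph{Passing from $\GG_t$ to $\GG^\sharp$.} Now let $Yu=w_0+\sum_jZ_jw_j$ with $|Z_j|_{\GG_t}\le1$, and put $\varepsilon=\|\nabla_{\GG_t}u\|+\sum_{j\ge0}\|w_j\|$. Clearly $\|\M_tu-u\|\preceq\varepsilon$. By (K1) and (K2), $\|\nabla_{\GG^\sharp}\M_tu\|\preceq\varepsilon$.

By (K1) and the second form of (K3), identity (\ref{YM}) expresses $Y\M_tu-\M_tw_0$ as a finite sum of terms $t^{-1/2}\K_0w$. The norms of the vectors $w$ have sum $\preceq\varepsilon$. By (K2), each term equals
$$\sum U\K w+Y\Big(\sqrt t\sum\K w\Big),\qquad |U|_{\GG^\sharp}\le1 .$$
Let $\chi$ be the sum of all the correctors $\sqrt t\,\K w$. By (K1), $\|\chi\|+\|\nabla_{\GG^\sharp}\chi\|\preceq\varepsilon$. By construction, $\|Y(\M_tu-\chi)\|^*_{\GG^\sharp}\preceq\varepsilon$. So $\M_tu-\chi$ is the required competitor.
\end{proof}

\subsection{A new symmetry}

If $t<1$, the hierarchy stops before the time of interest. The next lemma finds the symmetry responsible for this.

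\begin{lem}\label{L4}
Let $\fe$ be a Euclidean Lie algebra of type R with $\dim\fe\le N$ and $|[Z,W]|\le N|Z||W|$. Let $\fk$ be a subalgebra such that $\ad\fk$ is skew-symmetric. Let $\xi_0,\dots,\xi_q$, with $q\le N$, lie in the unit ball and satisfy $\kk(\xi_j,\fk)=0$. Suppose that $\sum\ad\xi_j\otimes\ad\xi_j$ has spectral radius one on $S^2\fe$. Then, with $C_1$ depending only on $N$, one of the following holds.
\begin{enumerate}
\item[\rm(a)] There is a compact semisimple subalgebra $\fl\not\subset\fk$ with $[\fk,\fl]\subset\fl$, on which $|Z|^2\le-C_1\kk_{\fl}(Z,Z)$.
\item[\rm(b)] There are $X$ with $|X|\le1$ and $[X,\fk]=0$, and a derivation $D\notin\ad\fk$ which is a polynomial in $\ad X$ without constant term, with the following bounds. We have $\sup_{\theta\in\R}\|e^{\theta D}\|\le C_1$, and every $W'\in D\fe$ equals $[X,W]$ for some $W$ with $|W|\le C_1|W'|$.
\end{enumerate}
\end{lem}

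\begin{proof}
Suppose that, for each $k$, there are data for which both alternatives fail with $C_1=k$. Along a subsequence they live on one Euclidean space, and the brackets $\beta_k$, the subspaces $\fk_k$ and the vectors $\xi_{j,k}$ converge to $\beta$, $\fk$ and $\xi_j$. The limit satisfies the same hypotheses.

Let $O$ be the compact group of orthogonal automorphisms of $\beta$. Let $O_k$ be the closure of the group generated by $\exp\ad\fk_k$. For large $k$, $O_k$ lies in any given neighbourhood of $O$. By the Montgomery--Zippin theorem \cite{MZ}, $O_k$ is then conjugate to a subgroup of $O$ by an orthogonal map tending to the identity. So we may assume $O_k\subset O$. By Mostow's theorem \cite{Mo}, a compact group of automorphisms preserves some Levi factor. Let $\fl$ be an $O$-invariant Levi factor of $\beta$; it is compact. Let $\mathfrak r$ be the radical and $\mathfrak n$ the nilradical of $\beta$.

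\emph{Case 1: $\fl\not\subset\fk$.} We lift $\fl$ by an equivariant form of the stability argument of \cite{PR}. Let $\pp$ be the differential of the cochain complex of $\fl$ with values in $(\fe,\beta)$, let $\pp^*$ be its adjoint, and let $\iota:\fl\to\fe$ be the inclusion. By Whitehead's lemmas the cohomology vanishes in degrees one and two. For a skew bilinear map $\beta'$ near $\beta$ and a linear map $\phi:\fl\to\fe$ near $\iota$, put
$$\Omega(x,y)=\beta'(\phi x,\phi y)-\phi\beta(x,y),\qquad F(\phi,\beta')=\pp^*\Omega+\pp\pp^*(\phi-\iota).$$
The derivative of $F$ in $\phi$ at $(\iota,\beta)$ is $\pp^*\pp+\pp\pp^*$, which is invertible. So $F(\phi,\beta_k)=0$ has a unique solution $\phi_k$ near $\iota$, and $\phi_k\to\iota$. Since $F$ is $O$-equivariant, $\phi_k$ commutes with $O_k$.

The two terms of $F$ are orthogonal, so $\pp^*\Omega=0$. The Jacobi identities for $\beta_k$ and $\beta$ give
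$$\sum_{\rm cyclic}\big\{\beta_k(\phi_kx,\Omega(y,z))-\Omega(\beta(x,y),z)\big\}=0 ,$$
whence $|\pp\Omega|\le o(1)|\Omega|$. The second cohomology vanishes, so $\Omega=0$ for large $k$. Thus $\phi_k(\fl)$ is an $O_k$-invariant subalgebra isomorphic to $\fl$. It is not contained in $\fk_k$, and it satisfies (a) with a bounded constant. This is a contradiction.

\emph{Case 2: $\fl\subset\fk$.} Then $\kk(\xi_j,\fl)=0$, so all $\xi_j$ lie in $\mathfrak r$. They do not all lie in $\mathfrak n$, since the spectral radius is not zero. Fix $j$ with $\xi_j\notin\mathfrak n$, and let $X_k$ be the $O_k$-average of $\xi_{j,k}$. Then $X_k$ commutes with $\fk_k$ and is Killing-orthogonal to it.

Derivations map $\mathfrak r$ into $\mathfrak n$, and $O_k$ is connected, so $O_k$ acts trivially on $\mathfrak r/\mathfrak n$. Along a subsequence, therefore, $X_k\to X\in\xi_j+\mathfrak n$. Hence the spectrum $\Sigma\subset i\R$ of $\ad X$ is not $\{0\}$.

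For $z\in\Sigma$, let $\Pi_z^k$ be the spectral projection of $\ad X_k$ for the eigenvalues near $z$, and put $D_k=\sum_zz\Pi_z^k$. This is a real polynomial in $\ad X_k$ without constant term. Brackets of generalized eigenvectors add eigenvalues, and $\Sigma+\Sigma$ is finite. So for large $k$ the ranges of the $\Pi^k_z$ form a grading, and $D_k$ is a derivation.

The projections converge. Hence $e^{\theta D_k}$ is uniformly bounded, and so is the inverse of $\ad X_k$ on $D_k\fe$. Finally, $\operatorname{tr}(D_k\ad X_k)$ tends to $\operatorname{tr}(\ad X)^2<0$, while $X_k$ is Killing-orthogonal to $\fk_k$. So $D_k\notin\ad\fk_k$, and (b) holds with a bounded constant. This is again a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}

Call $(\fh,\GG',Y')$ a \emph{state} if the following conditions hold.
\begin{enumerate}
\item[(S1)] $\fh$ is a Lie algebra of derivations of $\fG$ preserving $\tau$, $\GG'$ and $Y'$. Moreover $[\fh,\fh]=\ad\fs$ for an $\fh$-stable compact semisimple subalgebra $\fs\subset\fG$, possibly zero.
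\item[(S2)] $\GG'$ is positive definite, $\GG'\ge\GG^{\fs}$, $\tau(Y')=1$ and $|\tau(Z)|\le C|Z|_{\GG'}$.
\item[(S3)] $\dd(\cdot;\GG',Y')\asymp\dd(\cdot;\GG,Y)$ in every module.
\end{enumerate}
We also count $(0,\GG,Y)$ as a state; for it, bracket generation replaces positive definiteness. We show that each state yields either $\B$ or a state with larger $\dim\fh$. There are at most $(n+1)^2$ steps, so all constants depend only on $n$.

(i) \emph{Removing the symmetry.} The algebra $\fh$ is skew-symmetric for $\GG'$. So $\fh=\ad\fs\oplus\fa$, where the centre $\fa$ annihilates $\fs$ and generates a relatively compact group. Put $\fe=\fG\rtimes\fa$ and $\fk=\fs\oplus\fa$. The Killing form of $\fe$ is negative definite on $\fk$.

Let $(\GG^\perp,Y^\perp)$ be the projection of $(\GG',Y')$ to the Killing-orthogonal complement of $\fk$. Apply Subsection 2.2 to this pair. By (S3) and Lemmas \ref{L1} and \ref{L3},
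\begin{equation}\label{chain}
\dd(v;\GG,Y)\asymp\dd(\hat v;\GG^\sharp,Y^\perp)\asymp\dd(\hat v;\GG_t,Y^\perp).
\end{equation}

(ii) \emph{The case $t=1$.} Here $|Y^\perp|_{\GG_1}\le1$, so (\ref{harm}) allows us to replace $Y^\perp$ by $0$. Put $\hat\B=\exp\{|Z|_1<r\}$, with $r$ as in Lemma \ref{L3}. Then
$$\dd(\hat v;\GG_1,0)\asymp\sup_{h\in\hat\B}\|h\hat v-\hat v\|.$$
Indeed, $\succeq$ follows by integrating along one-parameter subgroups. For $\preceq$, use the competitor $\M_1\hat v$ and (K1). By the Campbell--Hausdorff formula, $\hat\B^2$ is covered by $C$ left translates of $\hat\B$.

Define $p:\mathbf G\rtimes\fa\to\mathbf G$ by $p(g\exp D)=g$ for $D\in\fa$, and put $\B=p(\hat\B)$. Since $\GG_1$ is $\fa$-invariant, $\B$ is $T$-invariant. It follows that $\B$ is symmetric, that $\B^k=p(\hat\B^k)$, and that $p(h\hat\B)=p(h)\B$. This proves $(i)$. It also shows that the supremum above equals $\omega(v)$, which proves $(iii)$. Property $(ii)$ follows from Lemma \ref{L2} and $\tau(p(\exp sY^\perp))=s$.

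(iii) \emph{The case $t<1$.} Apply Lemma \ref{L4} with the norm $|\cdot|_t$, to the vectors $tY^\perp$ and $\sqrt t\,U_i$.

In case (a), $\fl\subset[\fe,\fe]\subset\fG$. Put $\fs'=\fs+\fl$ and $\fh'=\fh+\ad\fl$. The algebra $\fs'$ is semisimple, being an extension of a semisimple algebra by $\fl$, and it is compact. Since $\fl\not\subset\fs$, the algebra $\fh'$ is larger than $\fh$. Let $\Lambda$ be the group of $\fl$. It has $|\cdot|_t$-diameter at most $C$, so $\|\Ad_g\|\le C$ for $g\in\Lambda$. Let $(\bar\GG,\bar Y)$ be the $\Lambda$-average of $(\GG_t,Y^\perp)$.

In case (b), $D$ annihilates $\fk$ and maps into $[\fe,\fe]\subset\fG\cap\ker\tau$. Put $\fs'=\fs$ and $\fh'=\fh\oplus\R D|_{\fG}$. The sum is direct because $D\notin\ad\fk$, while both $D$ and $\ad\fk$ vanish on $\fa$. Let $(\bar\GG,\bar Y)$ be the average of $(\GG_t,Y^\perp)$ over the closure of $e^{\R D}$.

In both cases $c\GG_t\le\bar\GG\le C\GG_t$, and
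$$Y^\perp-\bar Y=\sum_j[Z_j,W_j],\qquad\sum_j|Z_j|_t|W_j|_t\le C|Y^\perp|_t\le C/t .$$
In case (a) this follows by differentiating $\Ad_gY^\perp$ along a path of bounded length in $\Lambda$. In case (b) it holds because $Y^\perp-\bar Y\in D\fe$. Since $|\cdot|_{\GG_t}=\sqrt t\,|\cdot|_t$, condition (\ref{harm}) is satisfied. So we may replace $(\GG_t,Y^\perp)$ by $(\bar\GG,\bar Y)$ in (\ref{chain}).

This pair is invariant under $\fs'+\fa$, and in case (b) also under $D$. The group of $\fs'$, which is $\Lambda S$ or $S$, is short for $\bar\GG$. The image of the pair in $\fe/(\fs'+\fa)=\fG/\fs'$ is $\fh'$-invariant. Lift this image to the Killing-orthogonal complement of $\fs'$ in $\fG$, and add $\GG^{\fs'}$ to the square field. The resulting pair satisfies (S1) and (S2) with $\fh'$. It satisfies (S3) by parts (3) and (2) of Lemma \ref{L1}, applied with $\fs'$ and the old $\fa$. \qed

\subsection{Completion of the proof}

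Let $Y=X_0+\pp_s$. For $t>0$, apply Theorem \ref{T2} to the pair $(t\GG,tY)$ with $\tau=s/t$. Denote the resulting functionals by $\dd^t$ and $\omega^t$. Let $\B_t$ be the image of $\B$ in $G\times\R$, and let $\ell_t$ be word length with respect to $\B_t$. Put
$$V(t)=t^{-1}|\B_t|,$$
where $|\cdot|$ is Haar measure. The \emph{slices} of a subset of $G\times\R$ are its sections at fixed times.

We use two modules of smooth functions on $G\times\R$, with the action by right translation. In $\EE_\infty$, all left-invariant derivatives are bounded, and every seminorm is the supremum norm. In $\EE_2$, all left-invariant derivatives are square integrable on time slabs, and $\|\cdot\|_R$ is the norm of $L^2(\{|\tau|\le R\})$. To \emph{mollify} a function is to average its right translates against a smooth probability density supported in $\B_t$.

\begin{lem}\label{L5}
We have $cV(t)\le V(t')\le CV(t)$ for $t\le t'\le2t$, and $V$ is bounded on $(0,1]$. Every slice of $\B_t^k$ has measure at most $Ck^CV(t)$. Some slice of $\B_t$ has measure at least $cV(t)$.
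\end{lem}

\begin{proof}
Let $v\in\EE_\infty$ be the mollification of $\min(\ell_t,j)$. Then $\omega^t(v)\le3$, so $\dd^t(v)\le C$.

For $t\le t'\le2t$ we have $\dd^{t'}\le2\dd^t$, hence $\omega^{t'}(v)\le C$. Letting $j\to\infty$ gives $\ell_t\le C\ell_{t'}$.

For $t'\le t$, take a competitor $u$ that nearly attains $\dd^t(v)$. Then $\|u-v\|\le C$ and $\dd^{t'}(u)\le C\sqrt{t'/t}$, so $\omega^{t'}(u)\le C\sqrt{t'/t}$. Letting $j\to\infty$ gives
$$\ell_t\le C\big(1+\sqrt{t'/t}\,\ell_{t'}\big).$$
With Theorem \ref{T2}$(i)$, these two inequalities give the first assertion. They also give $\B_t^k\subset\B_{k^2t}^C$, and hence $|\B_t^k|\le Ck^C|\B_t|$.

By Theorem \ref{T2}$(ii)$, a slice of $\B_t^k$ can be moved by any time in $[0,t]$, using a right translation by an element of $\B_t^C$. So its measure is at most $|\B_t^{k+C}|/t$. Since $|\tau|\le C$ on $\B_t$, some slice of $\B_t$ has measure at least $cV(t)$. For $t\le1$ this slice lies in the projection of $\B_1^C$ to $G$, so $V$ is bounded there.
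\end{proof}

Below, norms of functions on $G$ are Lebesgue norms. The random operator $\Ad_{g_t}$ has moments of all orders, so $P_t$ preserves the smooth vectors of $L^2(G)$. For these, unimodularity gives
\begin{equation}\label{en}
\mathcal D_t(f)^2:=\|f\|_2^2-\|P_tf\|_2^2=2\int_0^t\!\!\int_G\GG(P_sf)\,dx\,ds .
\end{equation}
The functional $\mathcal D_t$ is a seminorm on $L^2(G)$, and $\mathcal D_t(f)\le\|f\|_2$.

\begin{lem}\label{L6}
$\|p_t\|_\infty\le C/V(t)$.
\end{lem}

\begin{proof}
First let $t=1$. By Lemma \ref{L5} there is $A\subset G$ with $A\times\{0\}\subset\B_1^2$ and $|A|\ge cV(1)$. Let $\mathcal A$ be the average of the right translations by $A$. Then $\|\mathcal Ah\|_2^2\le C\|h\|_1^2/V(1)$.

Choose $R=R(n)$ so that $\|u-\mathcal Au\|_{L^2(\{|s|\le1\})}\le C\dd^1_R(u)$ for all $u\in\EE_2$; this is possible by Theorem \ref{T2}$(iii)$. For $f\in C_c^\infty(G)$, take $u(\cdot,s)=P_{R+1-s}f$ for $|s|\le R$, cut off smoothly outside. For $|s|\le R$ we have $Yu=-\sum X_i(X_iu)$. So (\ref{en}) gives $\dd_R^1(u)\le C\mathcal D_{R'}(f)$, where $R'=2R+2$. Therefore
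$$\|P_{R'}f\|_2^2\le C\big(\|f\|_2^2-\|P_{R'}f\|_2^2\big)+C\|f\|_1^2/V(1).$$
Rescaling time and using density, we obtain for all $t>0$ and $f\in L^1\cap L^2$
$$\|P_{R't}f\|_2^2\le(1-c)\|f\|_2^2+C\|f\|_1^2/V(t).$$

Let $\|f\|_1=1$, and put $b(t)=V(t)\|P_tf\|_2^2$. Apply the last inequality $j$ times, with $t/(jR')$ in place of $t$. For a large $j=j(n)$, Lemma \ref{L5} gives $b(2t)\le\frac12b(t)+C$. Since $b$ is bounded near $0$, it follows that $b\le C$. Thus $\|p_t\|_2^2\le C/V(t)$. Finally, $\|p_{2t}\|_\infty\le\|p_t\|_2^2$.
\end{proof}

\begin{lem}\label{L7}
For $k\ge1$ there are $s_0\in[0,t]$ and a function $h$ on $G$ such that
$$ce^{-\ell_t(x,s_0)/k}\le h(x)\le Ce^{-\ell_t(x,s_0)/k},\qquad
\|h\|_2^2\ge cV(t),\qquad \mathcal D_t(h)\le \frac Ck\|h\|_2 .$$
Consequently, $H(t)\le\log V(t)+C$.
\end{lem}

\begin{proof}
Take $t=1$ and write $\ell=\ell_1$. Let $v$ be the mollification of $e^{-\ell/k}$. It lies in $\EE_2$ by Lemma \ref{L5}, and $|gv-v|\le Cv/k$ pointwise for $g\in\B_1$. By Theorem \ref{T2}$(ii)$ and Lemma \ref{L5}, the norms $\|v(\cdot,s)\|_2$ for $|s|\le C$ are comparable to one another, and their squares are at least $cV(1)$.

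Put $\varepsilon=\|v(\cdot,0)\|_2/k$. By Theorem \ref{T2}$(iii)$ there are $u,w_0,\dots,w_m$ with $Yu=w_0+\sum X_iw_i$, such that $u-v$, $X_iu$ and all $w_i$ have norm at most $C\varepsilon$ in $L^2(\{|s|\le1\})$. Choose $s_0\in[0,1]$ with $\|u(\cdot,s_0)-v(\cdot,s_0)\|_2\le C\varepsilon$, and put $h=v(\cdot,s_0)$.

For $s\in[s_0-1,s_0]$, the function $z(s)=P_{s_0-s}u(\cdot,s_0)-u(\cdot,s)$ satisfies
$$(\pp_s+L)z=-w_0-\sum_iX_i(w_i+X_iu),\qquad z(s_0)=0 .$$
Multiplying by $z$ and using Gronwall's lemma gives $\iint\GG(z)\le C\varepsilon^2$. By (\ref{en}), $\mathcal D_1(u(\cdot,s_0))\le C\varepsilon$. Hence $\mathcal D_1(h)\le C\varepsilon$, which proves the first assertion.

Let $g'_1$ be an independent copy of $g_1$. Put $\zeta=g_1^{-1}g_1'$ and $|\zeta|=\ell(\zeta,0)$. Then
$$\E\int h(x)h(x\zeta)\,dx=\|P_1h\|_2^2\ge(1-Ck^{-2})\|h\|_2^2 .$$
The integral inside the expectation never exceeds $\|h\|_2^2$. If $|\zeta|>2k^2$, then for every $x$ one of $(x,s_0)$ and $(x\zeta,s_0)$ has length greater than $k^2$. By Lemma \ref{L5} and the Cauchy--Schwarz inequality, the integral is then at most $\frac12\|h\|_2^2$, provided $k\ge C$. So $\P(|\zeta|>2k^2)\le Ck^{-2}$, and $\E\log(1+|\zeta|)\le C$.

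By Lemma \ref{L5}, the function $cV(1)^{-1}(1+\ell(\cdot,0))^{-C}$ has integral at most one for suitable constants. Gibbs' inequality then shows that the entropy of $\zeta$ is at most $\log V(1)+C$. Conditioning on $g_1$ shows that this entropy is at least $H(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
(1) We have $H(t)\ge-\log\|p_t\|_\infty$. So Lemmas \ref{L6} and \ref{L7} give
\begin{equation}\label{two}
\log V(t)-C\le-\log\|p_t\|_\infty\le H(t)\le\log V(t)+C .
\end{equation}
Now use Lemma \ref{L5}.

(2) The difference $I(s,t)=H(t+s)-H(t)$ is the mutual information of $g_s$ and $g_{t+s}$. By the Markov property it is non-increasing in $t$. For $s=t/(2j)$ with $j\in\mathbb N$, we get from (\ref{two})
$$jI(s,t)\le H(t)-H(t/2)\le C,\qquad\text{that is,}\quad I(s,t)\le Cs/t .$$
Let $g'_{t+s}$ be an independent copy of $g_{t+s}$. For bounded $F$, the variational formula for relative entropy gives
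$$I(s,t)\ge\E F(g_s,g_{t+s})-\big\{\E e^{F(g_s,g'_{t+s})}-1\big\}.$$
Take $F(x,y)=\varphi(x)\{f(y)-P_{t+s}f(e)\}$, where $\varphi\in C_c^\infty(G)$ and $\varphi(e)=0$. Put $\sigma^2=P_tf^2(e)-(P_tf(e))^2$. As $s\to0$,
$$\E F(g_s,g_{t+s})=2s\GG(\varphi,P_tf)(e)+o(s),$$
$$\E\varphi(g_s)^2=2s\GG(\varphi)(e)+o(s),\qquad\E|\varphi(g_s)|^3=o(s).$$
The term of first order in $\E e^{F(g_s,g'_{t+s})}$ vanishes. Dividing by $s$ and letting $j\to\infty$, we obtain
$$2\GG(\varphi,P_tf)(e)-\sigma^2\GG(\varphi)(e)\le C/t .$$
Choose $d\varphi(e)=a\,dP_tf(e)$ and optimize over $a\in\R$. This gives (\ref{RP}) at $e$, and left invariance gives it everywhere.
\end{proof}

\section{Applications of Theorem \ref{T1}}

\subsection{Exponential convergence on compact groups}

\begin{proof}[Proof of Corollary \ref{C1}]
Let $\|P_t\|_0$ be the operator norm on functions of mean zero in $L^2(G)$, and put $t_0=\inf\{t:\|P_t\|_0\le\frac12\}$. The operator $P_t^*P_t$ is compact. It is the convolution by a continuous probability density that is positive near $e$, so it fixes only constants. Hence $\|P_t\|_0<1$. It follows that $0<t_0<\infty$ and $\lambda>0$.

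Apply Lemma \ref{L7} at time $2t_0$, with $k=k(n)$ so large that $\|P_{2t_0}h\|_2^2\ge\frac34\|h\|_2^2$. Since also $\|P_{2t_0}h\|_2^2\le\|h\|_1^2+\frac14\|h\|_2^2$, Lemma \ref{L5} gives
$$cV(2t_0)\le\|h\|_2^2\le2\|h\|_1^2\le CV(2t_0)^2 .$$
So $V(2t_0)\ge c$. By Lemma \ref{L6} and Theorem \ref{T1}(1), $\|p_{t_0/2}\|_2^2\le C$.

Since $\|P_{t_0/2}\|_0>\frac12$, there is a non-trivial irreducible representation $\pi$ with $\|\pi(\mu_{t_0/2})\|>\frac12$. By the Plancherel formula, its dimension $d$ is at most $4\|p_{t_0/2}\|_2^2\le C$. The contraction $Q=\pi(\mu_{t_0/(2d)})$ has spectral radius at most $\varrho=e^{-\lambda t_0/(2d)}$. The Cayley--Hamilton theorem gives
$$\tfrac12<\|Q^d\|\le(1+\varrho)^d-1 .$$
Hence $\varrho\ge c$, that is, $t_0\le C/\lambda$.

For $t\ge4t_0$ we have
$$\|p_t-1\|_\infty\le\|p_{2t_0}\|_2^2\,\|P_{t-4t_0}\|_0\le C2^{-t/(2t_0)} .$$
For $1/\lambda\le t\le4t_0$, Theorem \ref{T1}(1) gives $\|p_t\|_\infty\le C$. This proves the upper bound. The lower bound holds because $\|p_t-1\|_1$ dominates the spectral radius of $\pi(\mu_t)$ for every non-trivial irreducible $\pi$.
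\end{proof}

In particular, no sequence of such diffusions in bounded dimension has a cutoff.

\subsection{Derivative estimates on homogeneous spaces}

Let $G$ act smoothly on the right on a manifold $M$, and let $\bar X_i$ be the induced vector fields. The semigroup of $\sum\bar X_i^2+\bar X_0$ is $\bar P_tf(x)=\int f(xg)\,\mu_t(dg)$. Let $\bar\rho$ be the control distance of $\bar X_1,\dots,\bar X_m$.

\begin{prp}\label{P1}
Assume {\bf (A)}. For bounded measurable $f$ on $M$ and $t>0$,
$$\sum_{i=1}^m(\bar X_i\bar P_tf)^2\le\frac Ct\big\{\bar P_tf^2-(\bar P_tf)^2\big\},\qquad
|\bar P_tf(x)-\bar P_tf(y)|\le\frac{C\bar\rho(x,y)}{\sqrt t}\|f\|_\infty .$$
\end{prp}

\begin{proof}
Apply Theorem \ref{T1}(2) to the function $g\mapsto f(xg)$. Then integrate along the lifts to $G$ of control paths.
\end{proof}

\section{Examples}

\subsection{Example A}

On $SU(2)$, let $[e_1,e_2]=e_3$ cyclically, and let $L=a^2e_1^2+be_2$ with $0<2b\le a^2$. In the adjoint representation, $L$ preserves the span of $e_1$ and $e_3$, and its characteristic polynomial there is $z^2+a^2z+b^2$. So $\lambda\le2b^2/a^2$, and the mixing time is at least of order $a^2/b^2$.

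The weighted brackets $\sqrt t\,ae_1$, $t^{3/2}abe_3$ and $t^2a^2be_2$ all reach unit size by time $(ab)^{-2/3}$. This is much earlier when $b\ll a^2$. The reason is that the noise rotates the drift and averages it out from time $a^{-2}$ on. The proof restarts the hierarchy at that time.

\subsection{Example B}

Consider
$$L=a^2\pp_\theta^2+b\,\pp_\theta+\cos\theta\,\pp_x+\sin\theta\,\pp_y,\qquad a>0,\ b\in\R,$$
on the group of motions of the plane. It describes a particle of unit speed whose direction turns randomly with a bias. Theorem \ref{T1} gives
$$a^2(\pp_\theta P_tf)^2\le\frac Ct\big\{P_tf^2-(P_tf)^2\big\},\qquad\|p_t\|_\infty\le C\|p_{2t}\|_\infty,$$
with an absolute constant, for all $a$, $b$ and $t$.

\subsection{Example C}

Proposition \ref{P1} applies whenever complete vector fields generate a finite-dimensional Lie algebra of type R in which the parabolic H\"ormander condition holds. This includes the operators $\pp_x^2+x^{2l}\pp_y^2$, $\pp_x^2+x^2\pp_y^2+y^2\pp_z^2$ and $\pp_x^2+x\pp_y$ of \cite{W}, whose algebras are nilpotent. The constant does not change when a drift from the same algebra is added, as long as {\bf (A)} still holds.

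\section{An extension of Theorem \ref{T1}}

The constant in Theorem \ref{T1} does not depend on how well H\"ormander's condition holds, so this condition can be dropped from the derivative estimate.

\begin{thm}
Let $G$ be a connected Lie group of polynomial growth, and let $X_0,\dots,X_m\in\mathfrak g$ be arbitrary. Then $(\ref{RP})$ holds for all $t>0$ and $f\in C_c^\infty(G)$, with $C$ depending only on $\dim G$.
\end{thm}

\begin{proof}
Let $(Z_a)$ be a basis of $\mathfrak g$. Apply Theorem \ref{T1}(2) to $L+\varepsilon\sum Z_a^2$, whose laws $\mu_t^\varepsilon$ converge weakly to $\mu_t$ as $\varepsilon\to0$. Let $\hat X_i$ be the right-invariant field that agrees with $X_i$ at $e$. Then $X_iP_t^\varepsilon f(e)=\int\hat X_if\,d\mu_t^\varepsilon$, and $\hat X_if$ is bounded and continuous. So both sides of (\ref{RP}) at $e$ pass to the limit.
\end{proof}

Polynomial growth cannot be dropped from Theorem \ref{T1}(1). On a unimodular group of exponential growth, the kernel of a Laplacian satisfies $\|p_t\|_\infty\le a e^{-bt^{1/3}}$ for large $t$ and some $a,b>0$ \cite{VSC}, which is incompatible with doubling.

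\end{document}
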